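# On the spectral measures of Jacobi matrices with linearly growing entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jacobi matrices whose off-diagonal entries grow like $n+\gamma$, with $\gamma>-1/2$, are studied. A theorem of Killip–Simon type is proved for them: the deviations of the entries are square summable with weight $1/n$ if and only if the spectral measure satisfies two explicit conditions. The first is a Szegő condition on unit intervals, and the second is a discrete $H^{1/2}$ condition on large scales. No smoothness is assumed, and singular spectrum is allowed.

## 1. Introduction

The first exact correspondence between a class of recurrence coefficients and a class of measures is the theorem of Szegő and Verblunsky on the unit circle (see [1]). It was followed by the strong Szegő theorem of Golinskii and Ibragimov [2]. On the real line, after the work of Deift and Killip [3], Killip and Simon [4] characterized the spectral measures of Hilbert–Schmidt perturbations of the free Jacobi matrix. Analogues are known for periodic and finite-gap backgrounds [5, 6], for the Marchenko–Pastur and Kesten–McKay laws [7], and for the strong theorem [8]. All these matrices are bounded.

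For unbounded matrices with continuous spectrum the known results go in one direction only. Conditions of bounded variation on the entries imply absolute continuity [9, 10], and absolutely continuous spectrum is stable under suitable random perturbations [11]. Conversely, regularity of the weight gives asymptotics of the entries [12, 13]. The criterion of Bessonov and Denisov for canonical systems [14] concerns measures with convergent logarithmic integral, and therefore excludes exponential tails. To our knowledge, the problem of extending the Killip–Simon theorem to this setting has remained open.

Linear growth is a case of particular interest. It is the border between the determinate and the indeterminate moment problem, and it is the growth conjectured for the Lanczos coefficients of generic many-body systems [15]. It is also a marginal case for the Riemann–Hilbert method, which has been carried out there under smoothness assumptions on the weight [13, 16].

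Let $\mu$ be a probability measure on $\mathbb R$ with infinite support and finite moments. Its orthonormal polynomials satisfy
$$xp_n=a_{n+1}p_{n+1}+b_np_n+a_np_{n-1},$$
and $J$ denotes the Jacobi matrix with entries $a_n$ ($n\ge1$) and $b_n$ ($n\ge 0$). We write $\nu'$ and $\nu_s$ for the density and the singular part of a measure $\nu$, and put $I_k=[k,k+1)$. Our aim is to prove the following statement.

**Theorem.** *Let $\gamma>-1/2$ and $d\sigma=(1+|x|)^{-2\gamma}e^{\pi|x|/2}d\mu$. Then*
$$\sum_{n\ge1}\frac{(a_n-n-\gamma)^2+b_n^2}{n}<\infty\tag{1.1}$$
*if and only if the numbers $s_k=\log\sigma(I_k)$, $k\in\mathbb Z$, are finite and*
$$\sum_k\Big(s_k-\int_{I_k}\log\sigma'\,dx\Big)<\infty,\qquad \sum_{k\ne l}\frac{(s_k-s_l)^2}{(k-l)^2}<\infty .\tag{1.2}$$

The terms of the first sum are nonnegative by Jensen's inequality. In particular, (1.1) forces $\mu'>0$ almost everywhere, while $\sigma_s$ can be any finite singular measure. The two conditions in (1.2) are independent. For $s>0$, the density $\sigma'\propto 2+(1+|x|)^{-s}\cos2\pi x$ always satisfies the second one, and satisfies the first exactly when $s>1/2$. The density $\sigma'\propto\exp(\log^s(2+|x|))$ always satisfies the first one, and satisfies the second exactly when $s<1/2$.

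We compare $J$ with the Jacobi matrix of the Meixner–Pollaczek polynomials. Section 2 contains two identities in the step-by-step form introduced in [4, 17]. They give the necessity of (1.2) in Section 3, and its sufficiency for smooth weights in Section 4. In Section 5 the Hankel determinant of a general measure is divided by that of a smooth weight, and the quotient is treated as a Gram determinant. This factorization was used, with a Meixner–Pollaczek reference weight, by Colomo and Pronko [18], following Slavnov [19]. The estimates for the reference polynomials are proved in the Appendix.

## 2. The reference matrix and the sum rules

We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ for a two-sided bound. The constants may depend on $\gamma$ and on the fixed measure under consideration.

Put $\lambda=\gamma+1/2$ and $\alpha_n=\sqrt{n(n+2\gamma)}$. The matrix $J^0$ with $a_n=\alpha_n$, $b_n=0$ has the Meixner–Pollaczek weight [20]
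$$w^0(x)=\frac{2^{2\lambda-2}}{\pi\Gamma(2\lambda)}\,|\Gamma(\lambda+ix/2)|^2 .$$
A superscript $0$ always refers to $J^0$. With $\Psi(t)=e^t-1-t$, define
$$\Lambda_n=\alpha_{n+1}^2\Psi\Big(\log\frac{a_{n+1}^2}{\alpha_{n+1}^2}\Big)+\frac{b_n^2}2,\qquad A(J)=\sum_{n\ge0}\frac{\Lambda_n}{n+2\lambda}.$$
Then $\Lambda_n\ge(a_{n+1}-\alpha_{n+1})^2+b_n^2/2$, and (1.1) is equivalent to $A(J)<\infty$.

We first restate (1.2). Let $\mathcal E(\nu;I)=\int_I\Psi(\log\nu')\,dx+\nu_s(I)$ and $\mathcal E(\nu)=\mathcal E(\nu;\mathbb R)$. Pointwise inequalities for $\Psi$ give, for $|r|\le C$ and any $W$,
$$\mathcal E(e^r\nu;I)\lesssim\mathcal E(\nu;I)+\int_Ir^2,\qquad \int|W|\,|d\nu-dx|\lesssim\|W\|_2\,\mathcal E(\nu)^{1/2}+\|W\|_\infty\mathcal E(\nu).\tag{2.1}$$
Moreover, for every constant $c$,
$$\mathcal E(e^{-c}\sigma;I_k)=\Big(s_k-\int_{I_k}\log\sigma'\Big)+\Psi(s_k-c).\tag{2.2}$$
Call the second sum in (1.2) the Douglas sum. It is finite for sequences in $\ell^2$. Hence (1.2) holds if and only if $\sum_k\mathcal E(e^{-c_k}\sigma;I_k)<\infty$ for some sequence $c_k$ with finite Douglas sum. By (2.1) and Stirling's formula, we may and do redefine $\sigma$ as $\mu/w^0$.

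If (1.2) holds, let $g(x)=\sum s_k\chi(x-k)$, where the translates of $\chi\in C_c^\infty$ form a partition of unity. Then $\mathcal E(e^{-g}\sigma)<\infty$, all derivatives of $g$ are bounded, $\sup_{|t-x|\le1}|g'(t)|$ is in $L^2(dx)$, and for each $\delta>0$
$$[g]^2:=\iint\frac{|g(x)-g(t)|^2}{(x-t)^2}\,dx\,dt<\infty,\qquad e^{|g(x)-g(t)|}\le C_\delta(1+|x-t|)^\delta .\tag{2.3}$$
For the last bound, compare averages of $s_k$ over consecutive dyadic blocks. Cauchy–Schwarz then gives $|s_k-s_l|^2\lesssim\log(2+|k-l|)$. Thus either side of the theorem makes the moment problem determinate.

Let $m_n(z)$ be the Weyl function of $J$ with its first $n$ rows and columns removed. On the real axis we use boundary values from above, and put $w_n=\operatorname{Im}m_n/\pi$, $w=w_0$, $\theta_n=\arg m_n\in[0,\pi]$. With $\psi_n(z)=\int p_n\,d\mu/(t-z)$, the standard relations [1] are
$$-\frac1{m_n}=z-b_n+a_{n+1}^2m_{n+1},\qquad m_n=-\frac{\psi_n}{a_n\psi_{n-1}},\qquad w=|a_n\psi_{n-1}|^2w_n ,\tag{2.4}$$
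$$-\frac1{a_n\psi_{n-1}}=p_n+a_nm_np_{n-1}.\tag{2.5}$$

The following weight plays the main role:
$$d_n(x)=(n+1)w_{n+1}^0(x)-nw_n^0(x).$$
In the Appendix we show that for $n\ge1$ and all $x$,
$$d_n>0,\qquad 0<\partial_x\theta_n^0\lesssim d_n+w_n^0,\qquad w_n^0\lesssim\frac1{n+|x|}.\tag{2.6}$$
For large $n$ and $|x|\le n/2$,
$$\sin\theta_n^0\asymp n|m_n^0|\asymp1,\qquad d_n\gtrsim\frac{x^2}{n^3},\qquad|\partial_x\log m_n^0|\lesssim\frac1{|x|}.\tag{2.7}$$
For each fixed $K$ and large $n$,
$$d_n\le C_K\,\partial_x\theta_n^0\qquad(|x|\le Kn).\tag{2.8}$$

We measure the deviation of $J$ from $J^0$ by
$$B_n(x)=-\log\frac{\sin\theta_n}{\sin\theta_n^0}+(\theta_n-\theta_n^0)\cot\theta_n^0 .$$
This is a convex function of $\theta_n$, and $B_n\ge(\theta_n-\theta_n^0)^2/2$ because $(-\log\sin)''\ge1$.

Call $J$ *regular* if $d\mu=w\,dx$ with $w$ smooth and positive and, for each $\varepsilon>0$, the function $w$ and its derivatives are $O(e^{(\varepsilon-\pi/2)|x|})$ while $1/w=O(e^{(\varepsilon+\pi/2)|x|})$. Then $m_0$ is smooth and zero-free up to the real axis, and has its usual asymptotic expansion at infinity in the closed half-plane. By (2.4), regularity is preserved when a row and column are added or removed.

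For regular $J$ put
$$\ell_n=\log\frac{m_n}{m_n^0}=u_n+iv_n,\qquad h_n=\log\frac{w_n}{w_n^0},\qquad E_n=-\int h_nw_n^0\,dx\ge0 .$$
Let also $S=\log(\sin\theta_n/\sin\theta_n^0)$ and $t=\log(a_{n+1}^2/\alpha_{n+1}^2)$. From (2.4),
$$h_n=S+u_n,\qquad h_{n+1}=S-u_n-t,\qquad \ell_n=\frac{b_n}z+\frac{a_{n+1}^2-\alpha_{n+1}^2+b_n^2/2}{z^2}+O(z^{-3}).$$
Use $\pi w_n^0=|m_n^0|\sin\theta_n^0$ and $\pi\alpha_{n+1}^2w_{n+1}^0=\sin\theta_n^0/|m_n^0|$, and close the contour in the upper half-plane. This gives
$$\int B_nw_n^0=E_n+\frac1\pi\int\operatorname{Im}(\ell_nm_n^0)=E_n,\tag{2.9}$$
$$\alpha_{n+1}^2\int B_nw_{n+1}^0=\alpha_{n+1}^2(E_{n+1}-t)+\frac1\pi\int\operatorname{Im}\frac{\ell_n}{m_n^0}=\alpha_{n+1}^2E_{n+1}+\Lambda_n .$$
Combining the two formulae, we obtain the first sum rule,
$$\int B_nd_n\,dx=\frac{\Lambda_n}{n+2\lambda}+(n+1)E_{n+1}-nE_n .\tag{2.10}$$

Suppose in addition that $[h_n]<\infty$. By the Cauchy–Riemann equations, the bilinear form of the seminorm in (2.3) satisfies $[f,u_n]=2\pi\int f\,dv_n$. Hence $[h_n]^2-[h_{n+1}]^2=4[S,u_n]=8\pi\int S\,dv_n$. Now
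$$S\,dv_n=B_n\,d\theta_n^0+d\int_{\theta_n^0}^{\theta_n}\log\frac{\sin\tau}{\sin\theta_n^0}\,d\tau ,$$
and the last integral vanishes at $x=\pm\infty$. This proves the second sum rule,
$$[h_n]^2-[h_{n+1}]^2=8\pi\int B_n\,\partial_x\theta_n^0\,dx .\tag{2.11}$$

## 3. The necessity of the spectral conditions

Assume $A(J)<\infty$. Let $J^{[n]}$ have the entries $a_1,\dots,a_n$ and $b_0,\dots,b_{n-1}$ of $J$, and those of $J^0$ elsewhere. It is regular, and (2.10) gives for this matrix
$$iE_i+\sum_{j\ge i}\int B_jd_j=\sum_{j=i}^{n-1}\frac{\Lambda_j}{j+2\lambda}.\tag{3.1}$$
As $n\to\infty$ its Weyl functions converge to those of $J$, so the phases converge weak-$*$. By convexity, $\sum_j\int B_jd_j\le A(J)$ holds for $J$ itself.

Since $w_0^0\lesssim w_1^0=d_0$, formulae (2.9) and (3.1) also bound $E_0$ uniformly in $n$. Relative entropy is lower semicontinuous, so $\log\mu'$ is locally integrable. It remains to control large $|k|$ in (1.2).

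Let $N$ be a large power of $2$, let $U=\{N/2\le|x|\le8N\}$, and let $k,l$ run over the integers with modulus in $[N,4N]$. Put
$$\varepsilon^2=\varepsilon_N^2=N^{-1/2}+\frac1N\sum_{j\le50N}\Lambda_j+\sum_{10N\le j\le50N}\int B_jd_j ,$$
where $B_j$ refers to $J$. Then $\sum_N\varepsilon_N^2<\infty$. We shall find numbers $c_k$ such that
$$\sum_k\mathcal E(e^{-c_k}\sigma;I_k)+\sum_{k\ne l}\frac{(c_k-c_l)^2}{(k-l)^2}\lesssim\varepsilon^2 .\tag{3.2}$$

**The level of truncation.** Let $\operatorname{dist}$ be the hyperbolic distance in the upper half-plane, and put $\Delta=\operatorname{dist}(m_n,m_n^0)$. For $20N\le n\le40N$ and almost every $x\in U$, we claim that
$$\log\cosh\Delta\lesssim B_{n-1}+B_n+B_{n+1}+b_n^2/n^2 .\tag{3.3}$$
The first relation in (2.4) describes a triangle, and the sine rule gives
$$|m_n|=-\frac{\sin(\theta_n+\theta_{n+1})}{(x-b_n)\sin\theta_{n+1}},\qquad a_n^2|m_n|=-\frac{(x-b_{n-1})\sin\theta_{n-1}}{\sin(\theta_{n-1}+\theta_n)}.$$
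If $B_n+B_{n+1}$ is below a small constant, the first formula and (2.7) give $\Delta\lesssim|v_n|+|v_{n+1}|+|b_n|/n$. In all cases the two formulae give $|u_n|\le C-\log\sin\theta_{n-1}-\log\sin\theta_{n+1}$. Since $\log\cosh\Delta\le C+|u_n|-\log\sin\theta_n$, the claim follows.

On $U$ we have $d_j\gtrsim1/N$ for the indices involved. Averaging (3.3) over $n$, we can therefore fix $n\in[20N,40N]$ with
$$\int_U\log\cosh\Delta\,dx\lesssim\varepsilon^2 .\tag{3.4}$$

**The density of the truncated matrix.** Let $Z=\sum_{j<n}\ell_j$, computed for $J^{[n]}$. The density $w^{[n]}$ of that matrix satisfies $H:=\log(w^{[n]}/w^0)=2\operatorname{Re}Z+\text{const}$. Let $Z_k$ and $c_k$ be the means of $Z$ and $H$ over $[k-3,k+3]$. We show that
$$\sum_k\int_{k-3}^{k+3}|Z-Z_k|^2+\sum_{k\ne l}\frac{(c_k-c_l)^2}{(k-l)^2}\lesssim\varepsilon^2 .\tag{3.5}$$
We split $Z$ into three terms, each of which satisfies the corresponding bound.

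Put $M=N/128$. The first term is $\sum_{M<j<n}\ell_j$. Its real part is $h_{M+1}/2$ up to a constant, and its imaginary part has the same seminorm. By (2.11), (2.6), (2.9) and (3.1), applied to $J^{[n]}$,
$$[h_{M+1}]^2\lesssim\sum_{M<j<n}\Big(\int B_jd_j+E_j\Big)\lesssim\varepsilon^2 .$$

Let $P_M$ be the monic polynomial and $G=p_M\psi_M$ the diagonal Green function of $J^{[n]}$. Since $G=(-1)^MP_M\,m_0\cdots m_M$,
$$\sum_{j\le M}\ell_j=-\log\frac{P_M}{P_M^0}+\log\frac G{G^0},$$
up to a constant multiple of $2\pi i$ on each half of $U$. These are the other two terms.

The $2M\times2M$ sections of $J$ and $J^0$ have norm at most $5M$, and differ by $O(\varepsilon\sqrt N)$ in Hilbert–Schmidt norm. By the Hoffman–Wielandt inequality, the zeros of $P_M$ and $P_M^0$ differ by $O(\varepsilon N)$ in $\ell^1$. So on $U$ the second term is $O(\varepsilon)$ and its derivative is $O(\varepsilon/N)$, which suffices.

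For the third term, let $\varrho$ be the spectral measure of $G$ and $\varrho_j$ its moments. Then
$$-xG(x)=\sum_{j<M}\varrho_jx^{-j}-x^{1-M}\int\frac{t^M\,d\varrho(t)}{t-x-i0},\qquad|\varrho_j|\le(5M)^j\quad(j\le M).$$
On $U$ the finite sum is within $1/2$ of $1$, and differs from its counterpart for $J^0$ by $O(\varepsilon N^{-1/2})$. By the weak-type bound for Cauchy transforms, the remainder is below $1/N$ outside a subset of $U$ of measure $O(N^2(5/64)^M)$. The same holds for $G^0$.

The weak-type bound, applied to the Herglotz functions $G$ and $-1/G$, also shows that $\int_U|\log G|^4$ grows at most polynomially in $N$, and likewise for $G^0$. So the exceptional set is negligible by Cauchy–Schwarz, and $\int_U|\log(G/G^0)|^2\lesssim\varepsilon^2$. This proves (3.5).

**A pointwise bound.** We next show that
$$|H-c_k|\lesssim1\quad\text{on }[k-1,k+1].\tag{3.6}$$
Put $\hat m=m_n^0(k)$ and $R=p_n+a_n\hat mp_{n-1}$. The zeros $z_j=x_j-iy_j$ of this polynomial lie in the open lower half-plane. On $[k-3,k+3]$, (2.7) gives $R=(p_n+a_nm_n^0p_{n-1})(1+O(1/n))$. By (2.4) and (2.5) for $J^{[n]}$, we have there
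$$\log\frac{\pi w^0|R|^2}{\operatorname{Im}\hat m}=-H+O(1/n),\qquad\vartheta:=-\arg R=\sum_{j<n}\theta_j^0+\operatorname{Im}Z+\text{const}+O(1/n).\tag{3.7}$$

The sum $\sum_{j<n}\theta_j^0$ has bounded derivative on $U$, by (2.6) and $\sum_{j<n}d_j=nw_n^0$. The function $\vartheta$ is increasing, and by (3.5) it is $O(\varepsilon)$-close in $L^2$ to a Lipschitz function. It is therefore uniformly $o(1)$-close to that function on $[k-\frac52,k+\frac52]$.

A zero $z_j$ increases $\vartheta$ by at least $\pi/2$ on $[x_j-y_j,x_j+y_j]$. Hence all zeros stay at a distance $c>0$ from $[k-2,k+2]$. On that interval each term of $\vartheta'=\sum y_j/|x-z_j|^2$ varies by a bounded factor, so $\vartheta'\lesssim1$. Consequently
$$(\log|R|)''\le\sum_j\frac{y_j^2}{|x-z_j|^4}\le\frac{\vartheta'}c\lesssim1 .$$
Also $(\log w^0)''$ is bounded. A function whose second derivative is bounded above, and whose $L^2$ norm on $[k-2,k+2]$ is bounded, is bounded on $[k-1,k+1]$. In view of (3.5) and (3.7), this proves (3.6).

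**The local entropy.** We return to $J$. Consider the measure $\nu=\pi|R|^2\mu/\operatorname{Im}\hat m$ and the Herglotz function
$$F(z)=\frac1\pi\int\frac{d\nu(t)}{t-z}-\frac{\operatorname{Re}\hat m}{\operatorname{Im}\hat m}.$$
The block of $(J-z)^{-1}$ on the sites $n-1,n$ is the inverse of $\begin{pmatrix}-a_np_n/p_{n-1}&a_n\\a_n&1/m_n\end{pmatrix}$. Evaluating its quadratic form on $(a_n\hat m,1)$ gives
$$F=\frac{XY-1}{X+Y},\qquad X=\frac{m_n-\operatorname{Re}\hat m}{\operatorname{Im}\hat m},\qquad Y=\frac{p_n/(a_np_{n-1})+\operatorname{Re}\hat m}{\operatorname{Im}\hat m}.$$
For real $Y$, the map $X\mapsto F$ is a hyperbolic rotation about $i$. Hence, for $|t-k|\le N/2$,
$$\operatorname{dist}(F(t),i)=\operatorname{dist}(m_n(t),\hat m)\le\Delta(t)+C|t-k|/n .$$

Let $\xi=\arg F-\pi/2$. Then $\cosh\operatorname{dist}(F,i)=\cosh(\log|F|)/\cos\xi$. Define
$$Q_k=\int_{k-2}^{k+2}\log\cosh\operatorname{dist}(F,i)\,dt+\Big(\int\frac{|\xi(t)|\,dt}{1+(t-k)^2}\Big)^2 .$$
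Since $|\xi|\le\pi/2$ everywhere, (3.4) and Young's inequality give $\sum_kQ_k\lesssim\varepsilon^2+N^{-1}\log^2N\lesssim\varepsilon^2$.

We claim that $\mathcal E(\nu;I_k)\lesssim Q_k$. Translate $k$ to $0$, and use the exponential representation of $F$ to write
$$F=e^rF_1,\qquad F_1(z)=i\exp\Big(\frac1\pi\int_{-2}^2\frac{\xi(t)\,dt}{t-z}\Big).$$
Here $F_1$ is a Herglotz function with measure $\nu_1/\pi$. The function $r$ is real analytic on $(-2,2)$, and $\nu=e^r\nu_1$ there. With $\Pi(t)=1/(\pi(1+t^2))$, the Poisson formula gives
$$\int\Pi\,(d\nu_1-dt-\log\nu_1'\,dt)=\operatorname{Im}F_1(i)-1-\log|F_1(i)|-\int_{-2}^2\Pi\log\cos\xi\lesssim Q_k ,$$
because $\operatorname{Im}F_1(i)\le|F_1(i)|$ and $|\log|F_1(i)||^2\lesssim Q_k$.

On $[-1,1]$ we have $|r'|^2\lesssim Q_k$. Moreover $r=\log|F|-\log|F_1|$ and $\|\log|F_1|\|_2^2=\int_{-2}^2\xi^2\lesssim Q_k$. So $r^2\lesssim Q_k$ at some point of $[-1,1]$, and hence on all of it. The claim follows from (2.1).

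By (3.7), $e^{-c_k}\sigma=e^{H-c_k+O(1/n)}\nu$ on $I_k$. Now (2.1), (3.5) and (3.6) give (3.2).

By (2.2), the bound (3.2) remains true with $s_k$ in place of $c_k$. Summing over $N$ gives the first condition in (1.2). For the second, let $e_i$ and $V_i$ be the mean and the variance of $s_k$ over $2^i\le|k|<2^{i+1}$. By (3.2), the sequence $V_i+(e_i-e_{i+1})^2$ is summable, and so are the contributions to the Douglas sum from equal or adjacent shells. Two shells with $j\ge i+2$ contribute $O\big(2^{i-j}(V_i+V_j+(e_i-e_j)^2)\big)$. This is summable by Cauchy–Schwarz, and the necessity is proved.

## 4. The smooth weights

Let $g$ be as in (2.3). Let $\tilde J$ be the regular matrix whose weight $\tilde w$ is $e^gw^0$, normalized. We first prove that
$$A(\tilde J)<\infty .\tag{4.1}$$

We need bounds far outside the oscillatory region. They hold for every regular matrix, and we omit the tildes. Since $w\gtrsim e^{-2|x|}$, we have $\int_{-n}^np_n^2\,dx\lesssim e^{2n}$. Expansion in Legendre polynomials gives $|p_n(z)|\le(C(1+|z|/n))^n$ for $n\ge1$. Thus $|p_n|+|p_n'|\le e^{|x|/40}$ for $|x|\ge K_1n$, with $K_1$ large, and $a_n\lesssim n$.

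Insert these bounds in $p_n\psi_n=\int p_n^2\,d\mu/(t-x-i0)$ and in the definition of $\psi_n$. For a larger constant $K$ and $|x|\ge K(n+1)$ we get
$$\operatorname{Re}(-xp_n\psi_n)\in[\tfrac12,2],\qquad|\operatorname{Im}(xp_n\psi_n)|=\pi|x|p_n^2w\le e^{-|x|},\qquad e^{-|x|/20}\le|\psi_n|\le1 .\tag{4.2}$$
In this region $p_n/p_{n-1}$ has the sign of $x$. So (2.4) shows that $\theta_n$ is within $O(e^{-|x|})$ of $\pi$ for $x>0$, and of $0$ for $x<0$. Also $\sin\theta_n=\pi w/(a_n|\psi_n\psi_{n-1}|)\gtrsim e^{-3|x|}$.

Apply this to both $\tilde J$ and $J^0$. Since $d_n\le(n+1)w_{n+1}^0\lesssim e^{|x|/20}\sin\theta_n^0$, we obtain $B_nd_n\lesssim e^{-|x|/2}$ for $|x|\ge K(n+1)$. The integrals over these regions are summable in $n$. On the complementary regions we use (2.8). For a large fixed $n_0$, the two sum rules then give
$$\sum_{n\ge n_0}\frac{\tilde\Lambda_n}{n+2\lambda}\le n_0E_{n_0}+\sum_{n\ge n_0}\int B_nd_n\le C+C[h_{n_0}]^2 .$$
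The right side is finite because $[h_0]=[g]<\infty$ and $[u_j]<\infty$ for each $j$. This proves (4.1).

We also need the density of states. For a weight $w$ put
$$y_n=p_n\sqrt w,\qquad\rho_N=\sum_{n<N}y_n^2,\qquad\Omega=x^2\sum_{n\ge0}\frac{y_n^2}{(n+1)^2}=x^2\sum_{N\ge1}\Big(\frac1{N^2}-\frac1{(N+1)^2}\Big)\rho_N .$$
In the rest of this section $y_n$ refers to $w^0$. The Appendix shows that
$$\Omega^0=\frac2\pi+O\Big(\frac1{1+|x|}\Big),\qquad ny_n^2\lesssim1\ \ (|x|\le n/2),\qquad n(y_n-y_{n-1})^2\lesssim1\ \ (x\ge x_0),\tag{4.3}$$
and that $n(y_n^2+y_{n-1}^2)\to1/\pi$ locally uniformly. The first two bounds imply $y_n^2\lesssim1$ and $\rho_N^0\lesssim\log(N+1)$ on the whole line.

For the weight $\tilde w$ we claim that, for every $\delta>0$,
$$\tilde\Omega-\frac2\pi\in L^2\cap L^\infty,\qquad\sup_x\tilde\rho_N\le C_\delta N^\delta,\qquad\frac{\tilde\rho_N}{\log N}\to\frac1{2\pi}\ \text{ locally uniformly}.\tag{4.4}$$
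Consider the Christoffel–Darboux kernel
$$k_N(x,t)=\alpha_N\frac{y_N(x)y_{N-1}(t)-y_{N-1}(x)y_N(t)}{x-t},\qquad\int k_N(x,t)^2dt=\rho_N^0(x).$$
The ratio $\tilde\rho_N(x)/\tilde w(x)$ is the maximum of $2P(x)-\int P^2\tilde w$ over polynomials of degree less than $N$. Testing with a multiple of the reproducing kernel of $w^0$ gives $\tilde\rho_N\ge2\rho_N^0-\int k_N^2e^{g(t)-g(x)}dt$. The reproducing property and Cauchy–Schwarz give $\tilde\rho_N\le\int k_N^2e^{g(x)-g(t)}dt$. Hence
$$|\tilde\rho_N(x)-\rho_N^0(x)|\le\int k_N(x,t)^2\big(e^{|g(x)-g(t)|}-1\big)\,dt .\tag{4.5}$$

Splitting this integral at $|t-x|=N$ proves the second claim in (4.4). For bounded $x$, (4.3) gives $k_N^2\lesssim(x-t)^{-2}$ when $|t|\le N/4$, while the range $|t|>N/4$ contributes $O(N^{\delta-1})$. So (4.5) is at most $C\eta\rho_N^0+C_\eta$ for every $\eta>0$. This proves the third claim, and shows that $\tilde\Omega$ is locally bounded.

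For the first claim we may assume, by symmetry, that $x$ is large and positive. Multiply (4.5) by $x^2N^{-3}$, sum over $N$, and take $\delta=1/4$ in (2.3). There are three ranges of $t$.

- The range $|t-x|\le1$ contributes $O(\sup_{|t-x|\le1}|g'(t)|)$, since $\Omega^0$ is bounded.
- For $1\le|t-x|\le x/2$, the last bound in (4.3) gives $k_N^2\lesssim N(y_{N-1}(x)^2+y_{N-1}(t)^2)/(x-t)^2$. The contribution is at most a constant times $\int_{|t-x|\ge1}|g(x)-g(t)|\,|x-t|^{-7/4}dt$. This is bounded, and it is in $L^2(dx)$ by Cauchy–Schwarz and $[g]<\infty$.
- The range $|t-x|\ge x/2$ contributes $O\big(x^{1/4}\sum_ny_n(x)^2/(n+1)\big)=O(x^{-3/4})$, by the first two bounds in (4.3).

This proves (4.4).

## 5. The factorization of the Hankel determinant

Assume now (1.2), and take $g$ and $\tilde J$ as above. Multiplying $\mu$ by a constant does not change $J$, so we may write $d\mu=\tilde w\,d\nu$ with $\mathcal E(\nu)<\infty$.

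If $\nu$ is replaced by Lebesgue measure outside $[-R,R]$, then $\mathcal E(\nu)$ does not increase, and all moments converge as $R\to\infty$. By Fatou's lemma it is enough to bound $A(J)$ when $d\nu=dx$ outside a compact set. The constants must depend only on $\gamma$, on $g$, and on an upper bound for $\mathcal E(\nu)$, as they do below.

Let $P_n$ and $\tilde P_n$ be the monic polynomials, and put $e^{L_n}=\int P_n^2d\mu\big/\int\tilde P_n^2\tilde w\,dx$. Then $L_n-L_{n-1}=\log(a_n^2/\tilde a_n^2)$. The Hankel determinants of the two measures are related by
$$D_N=\tilde D_N\det\Big(\int\tilde y_j\tilde y_k\,d\nu\Big)_{j,k<N},$$
and the last factor equals $\exp\sum_{n<N}L_n$. It is also the integral of $(\det\tilde y_j(x_i))^2/N!$ against $\nu^{\otimes N}$. So Jensen's inequality gives
$$\sum_{n<N}L_n\ge\int\tilde\rho_N\log\nu'\,dx .\tag{5.1}$$
The minimal property of $P_n$ gives $e^{L_n}\le\int\tilde y_n^2d\nu$. With (5.1) and (4.4), and with $\delta=1/20$ from now on, this yields
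$$\sum_{n<N}\Psi(L_n)\le\mathcal E(\nu)\sup_x\tilde\rho_N\lesssim N^\delta .\tag{5.2}$$

Expand $x\tilde P_n=P_{n+1}+\beta'P_n+\beta P_{n-1}+\cdots$. The first two power sums of the zeros of $P_n$ are $\sum_{k<n}b_k$ and $\sum_{k<n}(b_k^2+2a_k^2)$, where $a_0=0$. Dividing the expansion by $P_n$ and comparing terms at infinity, we find
$$\beta=a_n^2+\sum_{k<n}\Big(a_k^2-\tilde a_k^2+\frac{b_k^2-\tilde b_k^2}2\Big)+\frac12\Big(\sum_{k<n}(b_k-\tilde b_k)\Big)^2 .$$
Drop the last square, and call the rest $\tilde a_n^2(1+\eta_n)$. With $S_n=\sum_{k<n}\Lambda_k$, summation by parts gives
$$\tilde a_n^2\eta_n=S_n-\tilde S_n+\alpha_n^2L_n-2\sum_{k<n}(k+\lambda)L_k .\tag{5.3}$$
Put $X_n=\int x^2\tilde y_n^2\,(d\nu-dx)$. Bessel's inequality for $x\tilde P_n$ in $L^2(\mu)$ then gives
$$X_n+\tilde b_n^2\ge\tilde a_{n+1}^2(e^{L_{n+1}}-1)+\tilde a_n^2\big((1+\eta_n)_+^2e^{L_{n-1}}-1\big).\tag{5.4}$$
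We use this inequality twice: first to show that $L_n$ and $\eta_n$ are small, and then with its exact constants.

By (4.1), $\tilde S_n+\tilde b_n^2\lesssim n$. The function $W=x^2\sum_{N\le n\le2N}\tilde y_n^2/n^2$ is bounded by (4.4), and has integral $O(N)$. Hence (2.1) gives $\sum_{N\le n\le2N}|X_n|/n^2\lesssim\sqrt N$.

Together with (5.2), this shows that for large $N$ there is an $n\in[N,2N]$ at which $X_n/n^2$, $L_n$ and $L_{n\pm1}$ are all $O(N^{(\delta-1)/2})$. At this index (5.4) gives $\eta_n\le CN^{(\delta-1)/2}$. Also $\sum_{k\le2N}|L_k|\lesssim N^{(1+\delta)/2}$ by (5.2). From (5.3) we conclude that
$$S_N\lesssim N^{(3+\delta)/2},\qquad\text{and hence}\qquad\sum_{N\le k\le2N}(L_k-L_{k-1})^2\lesssim N^{(\delta-1)/2}.$$
By (5.2), any $N^{1/4}$ consecutive indices in $[N,2N]$ include one with $|L_k|\lesssim N^{\delta/2-1/8}$. The last display extends this bound to all of them. So $|L_n|\lesssim n^{-1/10}$, and (5.3) gives $|\eta_n|\lesssim|L_n|+n^{-2/5}$. Using (5.2) once more, and (4.1) for the last term, we obtain
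$$\sum_n\Big(|L_n|^3+|\eta_n|^3+\Big|\frac{\tilde a_n^2}{n^2}-1\Big|\,(|L_{n-1}|+|L_n|)+\frac{|L_n|}n\Big)\lesssim1 .\tag{5.5}$$

For small $\eta$ and $L$ we have
$$(1+\eta)^2e^L-1\ge2\eta+L-\tfrac12L^2-C(|\eta|^3+|L|^3),$$
because the quadratic part of the left side is $(\eta+L)^2-L^2/2$. Insert this and (5.3) in (5.4), divide by $(n+1)^2$, and sum over $n_0\le n<N$.

The terms $(L_{n+1}^2-L_{n-1}^2)/2$ telescope, and the errors are summable by (4.1) and (5.5). The linear terms add up to
$$4\sum_{n<N}L_n-4\sum_{k<N}(k+\lambda)L_k\sum_{k<n<N}\frac1{(n+1)^2}+O(1)=\frac4N\sum_{k<N}kL_k+O(1).$$
We arrive at
$$2\sum_{n_0\le n<N}\frac{S_n}{(n+1)^2}+\frac4N\sum_{k<N}kL_k\le C+\sum_{n<N}\frac{X_n}{(n+1)^2}.$$

Let $N\to\infty$. The last sum tends to $\int\tilde\Omega\,(d\nu-dx)$. By Abel summation, (5.1) and (4.4),
$$\limsup_{N\to\infty}\frac1N\sum_{k<N}kL_k\ge\liminf_{N\to\infty}\frac1{\log N}\sum_{k<N}L_k\ge\frac1{2\pi}\int\log\nu'\,dx .$$
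The constant $4/(2\pi)$ matches the constant $2/\pi$ in (4.4), and therefore
$$2\sum_{n\ge n_0}\frac{S_n}{(n+1)^2}\le C+\frac2\pi\,\mathcal E(\nu)+\int\Big(\tilde\Omega-\frac2\pi\Big)(d\nu-dx).$$
The right side is bounded by (2.1) and (4.4). The left side is at least a constant times $A(J)$. This completes the proof of the theorem.

We have not treated $\gamma\le-1/2$, nor a diagonal that grows linearly. The sum rules of Section 2 carry over to other Meixner–Pollaczek backgrounds, but the positivity statements in (2.6) would need a new proof.

## Appendix

We prove (2.6)–(2.8), (4.3) and the limit stated after (4.3). All quantities refer to $J^0$, and we omit the superscript. The starting point is an analogue of Nicholson's integral for Bessel functions.

With $\kappa_n^2=(2\lambda)_n/n!$, one has
$$\int e^{-itx}p_nw\,dx=(-i)^n\kappa_n\tanh^nt\,\cosh^{-2\lambda}t .$$
For $n=0$ this is the Fourier transform of the weight, and the recurrence relation gives the rest. These are the familiar $\mathfrak{su}(1,1)$ matrix elements (compare [18, Sect. 4]). It follows that
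$$|\psi_n(x)|^2=\kappa_n^2\int_0^\infty\!\!\int_0^\infty e^{ix(t-s)}(\tanh t\tanh s)^n(\cosh t\cosh s)^{-2\lambda}\,dt\,ds .$$
Change variables to $v=t-s$ and $u=\tanh t\tanh s$, and put $\tau=(1-u)/(1+u)$. Then
$$\cosh t\cosh s=\frac{\cosh v}{1-u},\qquad dt\,ds=\frac{du\,dv}{(1-u^2)\sqrt{1-\tau^2\operatorname{sech}^2v}} .$$
Expand the square root and integrate over $v$, using $(\operatorname{sech}^q)''=q^2\operatorname{sech}^q-q(q+1)\operatorname{sech}^{q+2}$. With $q_j=2\lambda+2j$, the result is
$$M_n:=\frac{|\psi_n|^2}{\pi w}=\sum_{k\ge0}T_{n,k},\qquad T_{n,k}=2\kappa_n^2\varphi_k(x)\int_0^1u^n(1-u)^{2\lambda-1}\tau^{2k}\frac{du}{1+u},\tag{A.1}$$
$$\varphi_k(x)=\prod_{j<k}\frac{2j+1}{2j+2}\cdot\frac{q_j^2+x^2}{q_j(q_j+1)} .$$
All terms are positive. Moreover $T_{n,0}\asymp1/(n+1)$, $nT_{n,0}\to1$, and $T_{n,1}\asymp(1+x^2)/(n+1)^3$.

In the variable $\tau$, the measure in (A.1) is a Beta$(q_k,n+1)$ density times the decreasing function $(1+\tau)^{-n-2\lambda}$. Its normalized second moment is at most that of the Beta density, so
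$$\frac{T_{n,k+1}}{T_{n,k}}\le\frac{q_k^2+x^2}{(q_k+n)^2}\le1-\frac n{2(q_k+n)}\qquad\text{if }x^2\le\frac{n^2}2+nq_k .$$
For large $n$, multiplying these inequalities gives
$$T_{n,k}\lesssim(1+k-k_0)^{-3}\,T_{n,k_0}\qquad(k\ge k_0).\tag{A.2}$$
Here we may take $k_0=0$ or $1$ when $|x|\le2n/3$, and $k_0=\lceil K^2n\rceil$ when $|x|\le Kn$. In particular $M_n\asymp1/n$ for $|x|\le2n/3$, and $nM_n\to1$ locally uniformly.

From (2.4),
$$\pi w_n=\frac1{\alpha_n^2M_{n-1}},\qquad|m_n|^2=\frac{M_n}{\alpha_n^2M_{n-1}},\qquad\sin^2\theta_n=\frac1{\alpha_n^2M_nM_{n-1}} .\tag{A.3}$$
Consequently
$$\pi d_n=\frac{n\sin^2\theta_n}{n+2\lambda}\big((n+2\lambda-1)M_{n-1}-(n+2\lambda)M_n\big).$$
The bracket is the series (A.1) with $u^n(1-u)^{2\lambda-1}$ replaced by $\frac d{du}\big(u^n(1-u)^{2\lambda}\big)$. Integration by parts turns it into (A.1) with the extra factor $(1-u+4k)/(1+u)$. Thus, for $n\ge1$,
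$$\sum_kkT_{n,k}\lesssim\frac{d_n}{\sin^2\theta_n}\lesssim\sum_k(1+k)T_{n,k}.\tag{A.4}$$

Next put $C_n=-\cot\theta_n$. By (2.4), $C_n+C_{n+1}=xM_n$, and by (A.3), $C_n\to0$ as $n\to\infty$. The functions
$$f_n(u)=n\int_0^1(1-s)^{n-1}(1+us)^{-n-2\lambda}\,ds$$
lie between $2^{-2\lambda-1}$ and $1$, and satisfy $\kappa_n^2f_n+u\kappa_{n+1}^2f_{n+1}=\kappa_n^2$. Hence $C_n$ is $x$ times the series (A.1) with $f_n(u)$ inserted in the integrals, since both solve the same recurrence and tend to zero. Differentiating,
$$\frac{\partial_x\theta_n}{\sin^2\theta_n}\asymp\sum_k\Big(1+\frac{x\varphi_k'}{\varphi_k}\Big)T_{n,k},\qquad\frac{x\varphi_k'}{\varphi_k}=\sum_{j<k}\frac{2x^2}{q_j^2+x^2}\le2k .\tag{A.5}$$

The estimates of Section 2 now follow. Formulae (A.4) and (A.5), with $M_n\sin^2\theta_n=\pi w_n$, give the first two statements in (2.6). The third follows from $M_{n-1}\ge T_{n-1,0}+T_{n-1,1}$. The bounds (2.7) follow from (A.2)–(A.5) with $k_0=0$, and so does (2.8) for $|x|\le n/2$. For $n/2\le|x|\le Kn$ we have $x\varphi_k'/\varphi_k\gtrsim k$ when $k\le k_0=\lceil K^2n\rceil$, while (A.2) gives $\sum_{k>k_0}kT_{n,k}\lesssim k_0T_{n,k_0}$. This proves (2.8).

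We turn to (4.3). Since $y_n=\operatorname{Im}\psi_n/(\pi\sqrt w)$, we have $y_n^2\le M_n/\pi$, which is the second bound. By (A.3), $\psi_n/\psi_{n-1}\to-i$ locally uniformly, and therefore $n(y_n^2+y_{n-1}^2)\to1/\pi$.

For the other two bounds we use a Turán determinant, in the manner of Máté and Nevai [21]. For $n\ge2$ let
$$\mathcal T_n=\frac{\alpha_n^2}2\Big[\Big(\frac1{\alpha_{n-1}}+\frac1{\alpha_n}\Big)y_n^2+\Big(\frac1{\alpha_n}+\frac1{\alpha_{n+1}}\Big)y_{n-1}^2\Big]-xy_ny_{n-1}.$$
Then $\mathcal T_n\to1/\pi$, and the recurrence relation gives
$$\mathcal T_{n+1}-\mathcal T_n=\frac{y_n^2}2\Big[x^2\Big(\frac1{\alpha_n}-\frac1{\alpha_{n+1}}\Big)+\alpha_{n+1}+\frac{\alpha_{n+1}^2}{\alpha_{n+2}}-\alpha_n-\frac{\alpha_n^2}{\alpha_{n-1}}\Big].$$
The bracket equals $x^2n^{-2}(1+O(1/n))+O(n^{-2})$, and it is comparable to $x^2/n^2$ for $|x|\ge x_0$. So $\mathcal T_n\le1/\pi$ for such $x$, and summation shows that $\Omega$ is bounded. By (4.2), the terms with $K(n+1)\le|x|$ are exponentially small. Summing again, we get $\Omega=2/\pi+O(1/|x|)$.

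Finally let $x\ge x_0$. The $y_n$ are uniformly bounded, so $\alpha_n(y_n^2+y_{n-1}^2)-xy_ny_{n-1}\le C$. If $x\le2\alpha_n$, the left side is at least $\alpha_n(y_n-y_{n-1})^2/2$.

If $x>2\alpha_n$, the recurrence shows that $y_j$ is positive and increasing in $j$ as long as $2\alpha_j\le x$. Hence
$$(x-2\alpha_n)\,y_ny_{n-1}\lesssim\sum_{2\alpha_j\le x}y_j^2\lesssim\Omega(x)\lesssim1 .$$
In both cases $n(y_n-y_{n-1})^2\lesssim1$, which is the last bound in (4.3).
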